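\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Or}{{\rm O}^{+}}
\newcommand{\Zo}{Z^{\circ}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Subvarieties of orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

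\begin{abstract}
The modular variety attached to the full orthogonal group of a lattice of signature $(2,n)$ is known to be of general type when $n$ is large.
We prove that the same holds for every subvariety of codimension at most $\delta n$, where $\delta>0$ is an absolute constant.
This establishes the orthogonal analogue of a conjecture of Freitag, with linear codimension in place of codimension one.
We obtain the same result for ball quotients over imaginary quadratic fields.
As an application, pluricanonical forms embed the modular variety outside a subset of codimension greater than $\delta n$.
\end{abstract}

\maketitle


\section{Introduction}\label{sec:intro}

By the work of Tai, Freitag and Mumford, the Siegel modular variety of genus $g\geq7$ is of general type.
Freitag \cite{Fr} conjectured that for large $g$ this property is shared by all subvarieties of codimension one,
and he, Weissauer \cite{We} and Tsuyumine \cite{Ts} studied the problem by means of holomorphic tensors.

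Now let $L$ be an integral lattice of signature $(2,n)$, let $\D$ be its symmetric domain, and let $\Or(L)$ be the group of isometries of $L$ that preserve $\D$.
Ma \cite{Ma1} proved that
\begin{equation*}
X=\Or(L)\backslash\D
\end{equation*}
is of general type whenever $n\geq108$.
The cusp forms used in his proof are lifts of vector-valued modular forms invariant under the orthogonal group of the discriminant form.
These are the forms counted by the equivariant Gauss sums of \cite{Ma2}.
The method does not control the common zeros of the resulting pluricanonical forms, and so it gives no information about a prescribed subvariety of $X$.

In this paper we treat all subvarieties of $X$ up to a codimension proportional to $n$.
Subvarieties are closed and irreducible, and a variety is said to be of general type if its smooth projective models are.
Our main result is the following.

\begin{theorem}[\S \ref{sec:proof}]\label{main}
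There are absolute constants $\delta>0$ and $n_0$ with the following property.
Let $L$ be a lattice of signature $(2,n)$ with $n\geq n_0$, and let $\Gamma$ be any arithmetic subgroup of $\Or(L_{\Q})$.
Then every subvariety of $\Gamma\backslash\D$ of codimension at most $\delta n$ is of general type.
\end{theorem}

No condition is imposed on the discriminant of $L$, on the torsion of $\Gamma$, or on the singularities and the position of the subvariety.
In particular, every prime divisor on an orthogonal modular variety of large dimension is of general type.
In terms of Hodge theory, consider a polarized integral variation of Hodge structure with Hodge numbers $(1,n,1)$, $n\geq n_0$, whose period map is generically finite.
If the base has dimension at least $(1-\delta)n$, it is of general type.

The proof also applies to the other series of domains that admit reflections.

\begin{theorem}[\S \ref{sec:ball}]\label{main ball}
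There are absolute constants $\delta>0$ and $m_0$ with the following property.
Let $\Lambda$ be a Hermitian lattice of signature $(1,m)$, $m\geq m_0$, over the integers of any imaginary quadratic field, and let $\mathbb{B}$ be the associated complex ball.
Then every subvariety of ${\rm U}(\Lambda)\backslash\mathbb{B}$ of codimension at most $\delta m$ is of general type.
\end{theorem}

In \S \ref{sec:canonical} we deduce from Theorem \ref{main} that $X$ is embedded by pluricanonical forms outside a closed subset of codimension greater than $\delta n$.

For torsion-free groups, mostly of large level, subvarieties have been studied by Nadel \cite{Na}, Bakker--Tsimerman \cite{B-T}, Brunebarbe \cite{Br} and Cadorel \cite{Ca}.
Such results do not descend to $\Or(L)$, since a finite quotient of a variety of general type may well be rational.
For groups with torsion, the criteria of \cite{C-R-T} and \cite{C-D-G} concern subvarieties not contained in the base locus of an auxiliary linear system.
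For the Kodaira dimension of the ambient varieties, see also \cite{G-H-S}, \cite{H-M} and \cite{H-M-Y}.

As in \cite{Ca} and \cite{C-D-G}, we construct a positively curved singular metric on the canonical bundle of the subvariety $Z$.
The main difficulty is to compensate for the ramification along the fixed loci of $\Or(L)$.
We do this on $Z$ itself, so that no base locus occurs.
An argument of Reid--Tai type shows that only the local monodromies $T$ with $\rk(T\mp1)$ at most a small multiple of $n$ matter.
We surround their fixed loci by tubes.
The volume of $Z$ in a tube grows rapidly with the radius, a principle due to Hwang--To \cite{H-T}.
On the other hand, the integrality of traces bounds the number of tubes through a point, by the polynomial method for sets with few distances \cite{Ko}.
For tubes of size a small power of $n$, the first effect beats the second.
Hence the tubes of bounded size carry only a small part of the volume of $Z$, even when counted with multiplicity.
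A Monge--Amp\`ere envelope then gives a function on $Z$ with the required poles.
This is done in \S \ref{sec:tubes}, after the cusps are treated in \S \ref{sec:cusps}.

The constants are effective, but our $\delta$ is very small and our $n_0$ is very large.
We do not compute them, and we do not improve Ma's bound in codimension $0$.
Some restriction on $Z$ is necessary: when $L$ contains two hyperbolic planes, $X$ contains a rational surface.
We do not know whether it is enough to assume $\dim Z\geq\varepsilon n$ for a fixed $\varepsilon>0$ and large $n$.


\section{Basic definitions}\label{sec:def}

The letter $C$ denotes a positive absolute constant which may change from line to line.
We always assume that $n$ exceeds a suitable absolute constant.
From now on $\Gamma=\Or(L)$ and $X=\Gamma\backslash\D$.
We write $dd^c=i\partial\bar\partial$.
A subspace is called isotropic if the bilinear form vanishes identically on it. Its dimension is then at most $2$.

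The domain $\D$ is one of the two components of
\begin{equation*}
\{\, [z]\in\PP(L_{\C}) \; | \; (z,z)=0, \ (z,\bar z)>0 \,\}.
\end{equation*}
We use the K\"ahler form $\omega=-dd^c\log(z,\bar z)$.
If $(z,\bar z)=1$, the \textit{Hodge metric} at $z$ is the positive definite form
\begin{equation*}
\langle v,w\rangle_z=4\,{\rm Re}\big((v,z)(w,\bar z)\big)-(v,w), \qquad v,w\in L_{\R}.
\end{equation*}
It equals $(\:,\:)$ on the plane $P_z$ spanned by ${\rm Re}\,z$ and ${\rm Im}\,z$, and $-(\:,\:)$ on $P_z^{\perp}$.
We write $\|\cdot\|_z$ for the Hermitian norm on $L_{\C}$ and for the operator norm.
The tangent space of $\D$ at $z$, with the metric $\omega$, is $(P_z^{\perp})_{\C}$ with this norm.
A real function $f$ satisfies $i\partial f\wedge\bar\partial f\leq|\partial f|^2\omega$.
It is called \textit{$\omega$-psh} if its sum with a local potential of $\omega$ is plurisubharmonic.

For $B\in\End(L_{\R})$ we put
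\begin{equation*}
\nu_B(z)=(Bz,\bar z)/(z,\bar z).
\end{equation*}
Its derivatives in the direction of a tangent vector $\xi$ are
\begin{equation}\label{eqn:derivative}
\partial_{\xi}\nu_B=(B\xi,\bar z), \qquad
\partial_{\xi}\bar\partial_{\xi}\nu_B=(B\xi,\bar\xi)+\nu_B\|\xi\|_z^2 .
\end{equation}
We say that $B$ is \textit{semipositive} if it is self-adjoint for $(\:,\:)$ and $(Bv,v)\geq0$ for all $v\in L_{\R}$.
Then $B=\sum_j(\cdot,w_j)w_j$ for some basis $(w_j)$ of $\im B$.
The nonzero eigenvalues of $B$ are those of the real symmetric matrix $G=((w_j,w_k))$.
Hence for semipositive $B$ we have
\begin{equation}\label{eqn:nilpotent}
B \ \textrm{is nilpotent} \iff \tr B^2=0 \iff \im B \ \textrm{is isotropic}.
\end{equation}
If $x$ is self-adjoint, then $xBx$ is again semipositive, with image $x(\im B)$.

\begin{lemma}\label{lem:semipositive}
Let $B$ be semipositive with spectral radius $r$.

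$(1)$ We have $\nu_B(z)\leq\|B\|_z\leq4\nu_B(z)+r$, and $B$ is the sum of an operator of norm $\leq r$ and an operator of rank $\leq2$.

$(2)$ Where $\nu_B>0$, we have $dd^c\log\nu_B\geq\omega$ and $|\partial\log\nu_B|^2\leq4+r/\nu_B$.
\end{lemma}

\begin{proof}
The nonzero singular values of $B$ are the eigenvalues of $(\langle w_j,w_k\rangle_z)$.
This matrix is the sum of $-G$ and a positive semidefinite matrix of rank $\leq2$ and trace $4\nu_B$, which gives (1).
The first inequality of (2) holds because $(Bz,\bar z)=\sum_j|(z,w_j)|^2$.
The second follows from (1) and the Cauchy--Schwarz inequality $|(B\xi,\bar z)|^2\leq(B\xi,\bar\xi)\,\nu_B$.
\end{proof}

Let $Z\subset X$ be a subvariety of dimension $p$.
We say that $Z$ is \textit{full} if no component of its inverse image in $\D$ lies in a rational hyperplane.
Let $\Zo\subset Z$ be a smooth dense Zariski open set over which this inverse image is an unramified covering.
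Then $\Gamma$-invariant forms on $\D$ induce forms on $\Zo$, and $\omega$ induces a K\"ahler form.
Integrals over $Z$ are taken on $\Zo$, and $\vol$ is the measure $\omega^p$.
Let $\bar Z$ be a smooth projective compactification of $\Zo$ whose boundary is a simple normal crossing divisor.
We recall three standard facts.

\begin{lemma}\label{lem:standard}
$(1)$ Near the boundary of $\bar Z$, the form $\omega$ is bounded by a multiple of the Poincar\'e metric.
In particular, $\vol(Z)<\infty$, and $\omega$ extends to a closed positive current on $\bar Z$.

$(2)$ If $\Theta$ is the density of $\omega^p$ in local coordinates on $\Zo$, then $dd^c\log\Theta\geq p\,\omega$.

$(3)$ Let $\vartheta$ be a $\Gamma$-invariant locally Lipschitz $(2p-1)$-form on $\D$.
If $|\vartheta|\,\omega^p$ and $d(\vartheta|_Z)$ are integrable on $Z$, then $\int_Zd\vartheta=0$.
\end{lemma}

\begin{proof}
The assertion (1) follows from the Ahlfors--Schwarz lemma and the Skoda--El Mir extension theorem.
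The bisectional curvature of $\D$ is
\begin{equation*}
-\|\xi\|^2\|\xi'\|^2-|(\xi,\bar\xi')|^2+|(\xi,\xi')|^2,
\end{equation*}
and that of a complex submanifold is no larger.
Summing over an orthonormal basis $\xi'$ of the tangent space of $\Zo$ and using Bessel's inequality, we get (2).
For (3) we pass to a torsion-free subgroup of finite index.
The quotient of $\D$ is then a complete manifold, so it has compactly supported cutoff functions which tend to $1$ and whose gradients tend uniformly to $0$.
We multiply $\vartheta$ by them and apply the Stokes formula on a resolution.
\end{proof}

In \S \ref{sec:cusps} and \S \ref{sec:tubes} we assume only that $Z$ is full and $p\geq n/3$.


\section{Cusps}\label{sec:cusps}

In this section we construct an $\omega$-psh function with poles at the cusps, and then estimate the volume of $Z$ near the cusps.
Both results are uniform in $L$ and $n$.

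Let $e\in L_{\Q}$ be a nonzero isotropic vector.
The normalization $(z,e)=1$ realizes $\D$ as a tube domain, in which $y={\rm Im}\,z \bmod e$ ranges over a positive cone $\cC_e$ of the Lorentzian space $(e^{\perp}/e)_{\R}$.
We have $(z,\bar z)=2(y,y)$.
For $v\in e^{\perp}/e$ let $N=e\wedge v$ be the endomorphism $x\mapsto(x,e)v-(x,v)e$.
Then $\exp(\tau N)$ is the translation by $\tau v$, and
\begin{equation}\label{eqn:mu}
\mu_N:=i\,\nu_N=(v,y)/(y,y).
\end{equation}
Let $\cN$ be the set of all such $N$ with $v\in\overline{\cC}_e\setminus\{0\}$ and $2N\in\End(L)$, where $e$ varies.
For $N\in\cN$ we have $\mu_N>0$, and the plane $\im N$ is positive semidefinite.

\subsection{A function with poles at the cusps}

\begin{lemma}\label{lem:common cusp}
$(1)$ For $N\in\cN$ we have $\|N\|_z\leq2\mu_N(z)$ and $|\partial\log\mu_N|\leq2$.

$(2)$ Let $z\in\D$.
The elements $N\in\cN$ with $\mu_N(z)<1/6$ are finite in number, and they can be written as $e\wedge v$, $v\in\overline{\cC}_e$, with a common $e$.
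\end{lemma}

\begin{proof}
(1) Write $N=v_1\wedge v_2$ with $v_1,v_2$ orthogonal for both $(\:,\:)$ and $\langle\:,\:\rangle_z$.
Their projections $v_1',v_2'$ to $P_z$ are then orthogonal.
We have $\|N\|_z=\|v_1\|_z\|v_2\|_z$ and $\mu_N(z)=\|v_1'\|_z\|v_2'\|_z$.
Since $(v_j,v_j)\geq0$, we have $\|v_j\|_z^2\leq2\|v_j'\|_z^2$.
This proves the first inequality, and the second follows by \eqref{eqn:derivative}.

(2) Finiteness follows from (1).
For two such elements we have $|\tr NN'|\leq2\|N\|_z\|N'\|_z<1/4$ and $4\tr NN'\in\Z$, so that $\tr NN'=0$.
Up to a nonzero factor, this trace is the determinant of the pairing between $\im N$ and $\im N'$.
Hence some nonzero rational vector of $\im N$ is orthogonal to $\im N'$.
It lies in $\im N'$, because a positive semidefinite subspace has dimension $\leq2$.
Thus any two of our planes share a rational isotropic line.

If one of the planes has only one isotropic line, all of them contain it.
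Otherwise all the planes are isotropic.
A plane meeting two others but missing their common line would then span with them an isotropic space of dimension $3$.
So again there is a common isotropic line $\Q e$.
It lies in the radical of each plane, whence $N=e\wedge v$ with $(v,v)\geq0$.
We have $v\in\overline{\cC}_e$ because $\mu_N>0$.
\end{proof}

\begin{proposition}\label{prop:cusp function}
There is a continuous $\Gamma$-invariant $\omega$-psh function $u\leq0$ on $\D$ such that for every $N\in\cN$
\begin{equation*}
u\leq\log2-\frac{1}{20\,\mu_N}.
\end{equation*}
\end{proposition}

\begin{proof}
We use a partial Legendre transform, as in Kiselman's minimum principle.
For a finite set $\Sigma=\{N_j=e\wedge v_j\}\subset\cN$ with a common $e$, put $y_a=y-\sum_ja_jv_j$ and
\begin{equation}\label{eqn:u Sigma}
u_{\Sigma}(z)=\inf_{a}\Big\{\log(y,y)-\log(y_a,y_a)-\frac15\sum_ja_j\Big\}.
\end{equation}
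The infimum is taken over $a_j\geq0$ with $y_a\in\cC_e$.
It is finite and $\leq0$.
It does not depend on the choice of $e$: for $z_a=\exp(-i\sum_ja_jN_j)z$, the condition is $[z_a]\in\D$, and $(y_a,y_a)/(y,y)=(z_a,\bar z_a)/(z,\bar z)$.
Since $-\log(y_a,y_a)$ is jointly convex in $(y,a)$, the function $u_{\Sigma}-\log(y,y)$ is convex in $y$.
Therefore $u_{\Sigma}$ is continuous and $\omega$-psh.

For $v,w\in\overline{\cC}_e$ we have $2(v,y)(w,y)\geq(v,w)(y,y)$, because the reflection fixing the line $\R y$ preserves $\cC_e$.
This says that $(v,y)/(y,y)$ is nonincreasing in the direction $w$.
Hence the derivative in $a_j$ of the expression in \eqref{eqn:u Sigma} is at least $2\mu_{N_j}(z)-1/5$.
So $u_{\Sigma}(z)$ does not change if we remove from $\Sigma$ the elements with $\mu_{N_j}(z)\geq1/10$.

Now put $\Sigma(z)=\{N\in\cN \,|\, \mu_N(z)<1/10\}$ and $u(z)=u_{\Sigma(z)}(z)$, with $u_{\emptyset}=0$.
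This is $\Gamma$-invariant.
Given $z_0$, let $\Sigma_0=\{N \,|\, \mu_N(z_0)<1/6\}$.
By Lemma \ref{lem:common cusp}, $u_{\Sigma_0}$ is defined and $\Sigma(z)\subset\Sigma_0$ for $z$ near $z_0$.
Thus $u=u_{\Sigma_0}$ near $z_0$, and $u$ is continuous and $\omega$-psh.
If $N\in\Sigma(z)$, we take the coefficient of $N$ to be $1/(4\mu_N(z))$ and the others to be $0$.
Then $(y_a,y_a)\geq(y,y)/2$, which gives the stated bound.
If $N\notin\Sigma(z)$, the bound follows from $u\leq0$.
\end{proof}

\subsection{Volume near the cusps}

Let $\cB$ be the set of nonzero semipositive $B\in\End(L)$ with isotropic image.
For $B,B'\in\cB$ we have, in the notation of \S \ref{sec:def},
\begin{equation}\label{eqn:trace BB}
\tr BB'=\sum_{j,k}(w_j,w_k')^2\leq\sum_j\|w_j\|_z^2\sum_k\|w_k'\|_z^2=16\,\nu_B(z)\,\nu_{B'}(z).
\end{equation}
This trace is an integer, and it vanishes exactly when the two images are orthogonal.
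We measure the distance to the cusps by the positive function
\begin{equation*}
\beta(z)=\min\big(1/4, \ \min_{B\in\cB}\nu_B(z)\big).
\end{equation*}

\begin{proposition}\label{prop:cusp volume}
There is an absolute constant $\kappa>0$ such that
\begin{equation*}
\int_Z\beta^{-\kappa p}\,\omega^p\leq C^p\vol(Z).
\end{equation*}
\end{proposition}

\begin{proof}
By \eqref{eqn:trace BB}, for $r<1/4$ the images of the $B\in\cB$ with $\nu_B(z)\leq r$ span an isotropic subspace.
Let $\beta'(z)$ be the least such $r$ for which this is a plane, and $\beta'(z)=1/4$ if there is none.
By Lemma \ref{lem:semipositive}, $\log\beta$ and $\log\beta'$ are Lipschitz with an absolute constant.
On $\{\beta<\beta'\}$ the $B$ with $\nu_B<\beta'$ determine a locally constant isotropic line $\Q e$.
We put $f_1=\log(|(z,e)|^2/(z,\bar z))$ there.
On $\{\beta'<1/4\}$ we have a locally constant isotropic plane $J$.
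We put $f_2=\log\mu_N$ there, where $N\in\cN$ has image $J$.
Both functions are defined up to additive constants.

We have $|\partial f_1|,|\partial f_2|\leq2$ and $dd^cf_1=\omega$.
Since $(v,y)$ is pluriharmonic, \eqref{eqn:mu} gives $dd^cf_2=\omega-i\partial l\wedge\bar\partial l$ with $l=\log(v,y)$ and $|\partial l|\leq4$.
Let $\chi$ be a fixed cutoff function of $\beta'$, equal to $1$ for $\beta'\leq1/16$ and to $0$ for $\beta'\geq1/8$.
Then
\begin{equation*}
\vartheta=(1-\chi)\,d^cf_1+\chi\,d^cf_2
\end{equation*}
is a $\Gamma$-invariant $1$-form on $\{\beta<1/32\}$ with $|\vartheta|\leq C$.
The form $d\vartheta-\omega$ is a sum of two products of $1$-forms of norm $\leq C$.
Hence $p\,d\vartheta\wedge\omega^{p-1}\geq(p-C)\,\omega^p$ on $Z$.

Let $W(r)=\vol(Z\cap\{-\log\beta\geq r\})$ for $r\geq4$.
Let $\phi$ be $0$ up to $r$, equal to $1$ from $r+\varepsilon$ on, and linear in between.
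Lemma \ref{lem:standard} (3), applied to $\phi(-\log\beta)\,\vartheta\wedge\omega^{p-1}$, gives
\begin{equation*}
(p-C)\,W(r+\varepsilon)\leq C\varepsilon^{-1}W(r).
\end{equation*}
Thus $W(r+C/p)\leq W(r)/2$ for all $r\geq4$, and the proposition follows by summation.
\end{proof}


\section{Tubes}\label{sec:tubes}

Let $1\leq c\leq n/12$ be an integer, to be fixed in Proposition \ref{prop:tube volume}, and put $R=4^9$.
Let $\cA$ be the set of nonzero self-adjoint $A\in\End(L)$ with the following properties.
\begin{enumerate}
\item $A$ has rank $\leq c$ and is diagonalizable over $\R$, with eigenvalues in $[-R,0]$.
\item For some eigenvalue $\gamma=\gamma_A$, the eigenspace contains a positive definite plane.
\item Either $\gamma=0$ or $[\Q(\gamma):\Q]\geq3$.
\end{enumerate}
In \S \ref{sec:proof} such endomorphisms will arise as polynomials in local monodromies.

The eigenspaces for the eigenvalues $\eta\ne\gamma$ are negative definite.
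If $\pi_{\eta}$ is the projection to one of them, then $-\pi_{\eta}$ is semipositive.
We put
\begin{equation*}
\rho_{\eta}=\nu_{-\pi_{\eta}}, \qquad h_A=\sum_{\eta\ne\gamma}|\eta-\gamma|\,\rho_{\eta},
\end{equation*}
and call $\{h_A\leq s\}$ the \textit{tube} of size $s$.
Lemma \ref{lem:semipositive} applies to $h_A$ with $r\leq R$.
The zero set of $h_A$ lies in the proper rational subspace $\ker A$ or $\im A$.
Since $Z$ is full, this set has measure zero in the inverse image of $Z$.

We first count the tubes through a point, then estimate their volume in $Z$, and finally construct a function on $\Zo$ with poles along their cores.

\subsection{Counting}

Let $\cA(z,s)=\{A\in\cA \,|\, h_A(z)\leq s\}$, where $s\geq1$.
We write $A-\gamma$ as a difference of two semipositive operators, according to the sign of $\eta-\gamma$.
By Lemma \ref{lem:semipositive}, every $A\in\cA(z,s)$ has $\|A\|_z\leq Cs$ and is the sum of an operator of norm $\leq C$ and one of rank $\leq4$.
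In particular, $\cA(z,s)$ is finite.
A product of $k\leq6$ of its elements has rank $\leq c$ and norm $\leq Cs^6$, and all but $24$ of its singular values are $\leq C$.
Hence
\begin{equation}\label{eqn:trace bound}
|\tr(A_1\cdots A_k)|\leq C(c+s^6), \qquad A_j\in\cA(z,s), \quad 1\leq k\leq6.
\end{equation}

We use the following form of the polynomial method.

\begin{lemma}\label{lem:polynomial}
Let $\cS\subset\End(L)$ be a finite set and $M\geq1$ an integer.
Suppose that for each $A\in\cS$ we are given at most $9$ polynomials of degree $\leq4$ on $\End(L_{\R})$ which vanish at $A$ and take values in $\Z\cap[-M,M]$ on $\cS$.
Let $\cS_A$ be the set of their common zeros in $\cS$.
Then $\cS$ is covered by at most $n^{CM}$ of the sets $\cS_A$.
\end{lemma}

\begin{proof}
Choose $A_1,A_2,\dots$ successively, with $A_k\notin\cS_{A_j}$ for $j<k$, until $\cS$ is covered.
Let $Q_j$ be the product of $P^2-l^2$ over $1\leq l\leq M$ and over the polynomials $P$ attached to $A_j$.
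Then $Q_j(A_j)\ne0$, while $Q_j(A_k)=0$ for $k>j$.
So the $Q_j$ are linearly independent polynomials of degree $\leq72M$ in $(n+2)^2$ variables.
\end{proof}

\begin{lemma}\label{lem:planes}
Let $S\geq1$ and $z\in\D$.
There are at most $n^{CS^2}$ rational isotropic subspaces such that every $B\in\cB$ with $\nu_B(z)\leq S$ has its image in one of them.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:polynomial} with the polynomial $\tr(B_1\,\cdot\,)$ attached to $B_1$, using \eqref{eqn:trace BB}.
Our set is covered by $n^{CS^2}$ subsets, on each of which $\im B\perp\im B_1$ for a fixed $B_1$.
From such a subset we remove the $B$ with $\im B\subset\im B_1$, and apply the lemma again to the rest.
On each new subset, $\im B$ is orthogonal to $J=\im B_1+\im B_2$ for a fixed $B_2$ in the rest.
The space $J$ is isotropic and strictly larger than $\im B_1$.
Hence it is a maximal isotropic subspace, and $\im B\subset J$.
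\end{proof}

\begin{proposition}\label{prop:count}
For $1\leq s\leq n$ we have
\begin{equation*}
|\cA(z,s)|\leq n^{C(c+s^6)}\,\beta(z)^{-(c+2)}.
\end{equation*}
\end{proposition}

\begin{proof}
For $A,A'\in\cA(z,s)$ we write $x=A'-A$.

(1) We first count the elements with $\gamma\ne0$.
We attach to $A$ the nine polynomials $\tr(xA^jxA^k)$ in $A'$, where $0\leq j,k\leq2$.
By \eqref{eqn:trace bound} and Lemma \ref{lem:polynomial}, it suffices to show that their vanishing implies $x=0$.
Write the semipositive operator $B=-(A-\gamma)^2$ as $\sum_j(\cdot,w_j)w_j$.
Then
\begin{equation*}
0=\tr(xBxB)=\sum_{j,k}(xw_j,w_k)^2 .
\end{equation*}
So the form $(x\,\cdot\,,\cdot)$ vanishes on $\ker(A-\eta)\times\ker(A-\eta')$ whenever $\eta,\eta'\ne\gamma$.
Since $x$ and $A$ are rational, we may replace $\gamma$ here by any of its conjugates.
There are at least three of them, so the form vanishes for all $\eta,\eta'$.
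Thus $x=0$.

(2) We next count the elements with $\gamma=0$ and of a given rank.
They are semipositive.
We attach to $A$ the polynomial $\tr((xAx)^2)$ in $A'$.
By \eqref{eqn:trace bound}, Lemma \ref{lem:polynomial} and \eqref{eqn:nilpotent}, at the cost of a factor $n^{C(c+s^6)}$ we may fix $A$ and count only the $A'$ with $xAx\in\cB\cup\{0\}$.
Put $W=\im A$, which is negative definite.
The operator $xAx$ has image $xW$ and norm $\leq Cs^3$.
By Lemma \ref{lem:planes}, at the cost of a factor $n^{Cs^6}$ we may also assume that $xW\subset J$ for a fixed isotropic subspace $J$.

Since $W\cap J=0$ and $A$ is bijective on $W$, the map $A'=A+x$ is injective on $W$.
As the ranks agree, $\im A'=A'W\subset W+J$.
Thus $x$ belongs to the real vector space
\begin{equation*}
E=\{\, x \ \textrm{self-adjoint} \; | \; \im x\subset W+J, \ xW\subset J \,\}.
\end{equation*}
The kernel of the restriction $E\to{\rm Hom}(W,J)$ consists of self-adjoint operators with image in $(W+J)\cap W^{\perp}$, a space of dimension $\leq2$.
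Hence $\dim E\leq2c+3$.

It remains to show that our points in $E$ are well separated.
Let $A'\ne A''$ be two of the elements being counted, and put $x'=A''-A'$ and $B=x'A'x'$.
If $B=0$, then $A''=A'$ on $\im A'$.
As the ranks agree, the two operators then have the same image, hence the same kernel, and are equal.
So $B\ne0$.
If $\|B\|_z<\beta(z)$, the integral matrix $B$ has spectral radius $<1$ and is therefore nilpotent.
Then $B\in\cB$ and $\nu_B(z)<\beta(z)$, which is absurd.
Consequently
\begin{equation*}
\beta(z)\leq\|B\|_z\leq Cs\,\|A''-A'\|_z^2 .
\end{equation*}
Our points lie in a ball of radius $Cs$ in $E$.
By comparison of volumes, their number is at most $(Cs^{3}/\beta(z))^{c+2}$.
\end{proof}

\subsection{Volume of tubes}

For $s\leq n$ we put
\begin{equation*}
V(s)=\int_Z|\cA(z,s)|\,\omega^p .
\end{equation*}

\begin{proposition}\label{prop:tube volume}
There is an absolute constant $0<c_0\leq1/12$ such that the following holds for $c=[c_0n]$.
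If $t\geq R$ and $n$ is large in terms of $t$ only, then $V(t)\leq\vol(Z)/2$.
\end{proposition}

\begin{proof}
We take $c_0<\kappa/3$.
Propositions \ref{prop:cusp volume} and \ref{prop:count} give
\begin{equation}\label{eqn:upper}
V(s)\leq C^p\,n^{C(c+s^6)}\vol(Z), \qquad 1\leq s\leq n.
\end{equation}

Let $s\geq R$ and $s'=s\exp(10/p)\leq n$.
We shall show that $V(s')\geq2V(s)$.
Choose a smooth nonincreasing function $\phi$ which is $1$ up to $\log s$ and $0$ from $\log s'$ on, with $|\phi'|\leq p/5$.
For $\varepsilon>0$ consider the $\Gamma$-invariant form
\begin{equation*}
\sum_{A\in\cA}\phi(\log h_A)\,d^c\log(h_A+\varepsilon)\wedge\omega^{p-1}.
\end{equation*}
By \eqref{eqn:derivative}, this form and its differential are bounded by a multiple of $|\cA(z,s')|$, which is integrable by \eqref{eqn:upper}.
So Lemma \ref{lem:standard} (3) applies.
By Lemma \ref{lem:semipositive} we have $dd^c\log(h_A+\varepsilon)\geq h_A(h_A+\varepsilon)^{-1}\omega$, and $|\partial\log h_A|^2\leq5$ where $h_A\geq R$.
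We obtain
\begin{equation*}
p\int_Z\sum_{A}\phi(\log h_A)\frac{h_A}{h_A+\varepsilon}\,\omega^p\leq5\cdot\frac p5\cdot\big(V(s')-V(s)\big).
\end{equation*}
Since $Z$ is full, the limit of the left side as $\varepsilon\to0$ is at least $pV(s)$.
This proves our claim.

By iteration, $V(t)\leq2(t/s)^{p/15}V(s)$ for $t\leq s\leq n$.
We take $s=n^{1/7}$.
By \eqref{eqn:upper} and $n/3\leq p\leq n$,
\begin{equation*}
V(t)\leq(Ct)^n\cdot n^{-n/315+Cc_0n+Cn^{6/7}}\vol(Z).
\end{equation*}
It suffices to choose $c_0$ so that $Cc_0<1/315$.
\end{proof}

From now on $c=[c_0n]$.

\subsection{A function with poles along the fixed loci}\label{ssec:envelope}

We will need poles of high order in the directions where $\eta$ is very close to $\gamma$.
The tubes are very wide in these directions, which leaves room for the following modification of $h_A$.

Put $b=n^{16}$.
Since $\log b>5\log n^3$, there is a smooth function $H$ on $\R$ with
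\begin{equation*}
H'=n^3 \ \textrm{on} \ (-\infty,0], \qquad H(x)=x-\log b \ \textrm{on} \ [\log b,\infty), \qquad -H'/5\leq H''\leq0 .
\end{equation*}
Let $g(\rho)=\exp H(\log\rho)$.
Thus $g(\rho)=g(1)\rho^{n^3}$ for $\rho\leq1$, and $g(\rho)=\rho/b$ for $\rho\geq b$.
For $A\in\cA$ we put
\begin{equation*}
h_A'=\sum_{|\eta-\gamma|>1/b}|\eta-\gamma|\,\rho_{\eta}, \qquad
h_A''=\sum_{0<|\eta-\gamma|\leq1/b}\rho_{\eta}, \qquad
\varrho_A=h_A'+g(h_A'').
\end{equation*}
Then $\varrho_A$ is smooth on $\D$, and $h_A\leq\varrho_A+1$.

\begin{lemma}\label{lem:varrho}
The function $\log\varrho_A$ is plurisubharmonic.
There is an absolute constant $C_1$ such that $|\partial\log\varrho_A|^2\leq C_1$ where $\varrho_A\geq1$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:semipositive} to $h_A'$ with $r\leq R$, and to $\rho=h_A''$ with $r\leq1$.
Where $\rho\leq1$, the function $H$ is affine.
Where $\rho\geq1$, we have $dd^cH(\log\rho)\geq(H'+5H'')\omega\geq0$.
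So $\log g(\rho)$ is plurisubharmonic.
The same holds for $\log h_A'$, and hence for $\log\varrho_A$.

The function $\rho g'(\rho)=e^HH'$ is increasing, because $H'^2+H''>0$.
Hence it is $\leq1$ for $\rho\leq b$, and it is $\leq\rho$ for $\rho\leq1$.
It equals $g(\rho)$ for $\rho\geq b$.
Since $|\partial\log\rho|^2\leq4+1/\rho$, we get $|\partial g(\rho)|\leq\sqrt5\,(1+g(\rho))$.
We also have $|\partial h_A'|\leq C(1+h_A')$.
\end{proof}

\begin{proposition}\label{prop:envelope}
There is an $\omega$-psh function $\psi\leq0$ on $\Zo$, not identically $-\infty$, such that $\psi\leq9\log\varrho_A$ on the inverse image of $\Zo$ for every $A\in\cA$.
\end{proposition}

We use three facts on the Monge--Amp\`ere measure ${\rm MA}(\psi)=(\omega+dd^c\psi)^p$ of a bounded $\omega$-psh function.
For the first two see \cite{Be-T} and \cite{G-Z}.

\begin{enumerate}
\item[(a)] If $f$ is bounded and continuous on $\Zo$, there is a largest $\omega$-psh function $\psi\leq f$, and ${\rm MA}(\psi)=0$ on $\{\psi<f\}$.
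\item[(b)] If $\psi\leq\psi'$ on an open set, then ${\rm MA}(\psi)\leq{\rm MA}(\psi')$ on the subset where $\psi=\psi'$. This follows from Demailly's inequality for ${\rm MA}(\max(\psi,\psi'))$.
\item[(c)] If $\psi$ is bounded and $\omega$-psh on $\Zo$, then $\int_{\Zo}{\rm MA}(\psi)=\vol(Z)$.
\end{enumerate}
To see (c), note that $\omega$ and $\omega+dd^c\psi$ extend to cohomologous closed positive currents on $\bar Z$.
Their potentials are locally bounded on $\Zo$ and have bounded difference.
Such currents have the same non-pluripolar mass by \cite{B-E-G-Z} Theorem 1.16.

\begin{proof}[Proof of Proposition \ref{prop:envelope}]
For a suitable absolute constant $t_0\geq R$, there is a smooth nondecreasing function $\chi$ on $\R$ with
\begin{equation*}
\chi'=9 \ \textrm{on} \ (-\infty,0], \qquad \chi=0 \ \textrm{on} \ [\log t_0,\infty), \qquad \chi''\geq-1/C_1 .
\end{equation*}
Then $\chi(x)\leq9x$ for all $x$.
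Let $\chi_j$ be smooth nondecreasing functions, decreasing to $\chi$, such that $\chi_j$ equals $\chi$ on $[-j,\infty)$, is convex on $(-\infty,0]$, and is constant near $-\infty$.
By Lemma \ref{lem:varrho}, the smooth function
\begin{equation*}
u_{A,j}=\chi_j(\log\varrho_A)
\end{equation*}
is $\omega$-psh on $\D$.
It is supported in the tube of size $t=t_0+1$.

On this tube $h_A'\leq t$, and on the support of $u_{A,j}$ also $h_A''\leq bt$.
By Lemma \ref{lem:semipositive} and \eqref{eqn:derivative}, the forms $d^cu_{A,j}$ and $dd^cu_{A,j}$ are bounded in terms of $n$ and $j$.
So we may apply Lemma \ref{lem:standard} (3) to
\begin{equation*}
\sum_{A\in\cA}d^cu_{A,j}\wedge\sum_{k=0}^{p-1}(\omega+dd^cu_{A,j})^k\wedge\omega^{p-1-k}.
\end{equation*}
Together with Proposition \ref{prop:tube volume}, this gives
\begin{equation}\label{eqn:mass}
\int_Z\sum_{A\in\cA(z,t)}{\rm MA}(u_{A,j})=V(t)\leq\vol(Z)/2 .
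\end{equation}

The function $f_j=\min(0,\min_Au_{A,j})$ is $\Gamma$-invariant, bounded, and locally a minimum of finitely many smooth $\omega$-psh functions.
Let $\psi_j$ be the largest $\omega$-psh function $\leq f_j$ on $\Zo$.
It is bounded, since constants are $\omega$-psh.
By (a), the measure ${\rm MA}(\psi_j)$ is locally carried by the set $\{\psi_j=0\}$ and the sets $\{\psi_j=u_{A,j}<0\}$.
By (b), (c) and \eqref{eqn:mass},
\begin{equation*}
\vol(Z)=\int_{\Zo}{\rm MA}(\psi_j)\leq\vol\{\psi_j=0\}+\vol(Z)/2 .
\end{equation*}
The sequence $\psi_j$ is decreasing, and so is the sequence of sets $\{\psi_j=0\}$.
Their intersection has volume $\geq\vol(Z)/2$.
Hence $\psi=\lim\psi_j$ is not identically $-\infty$, and it is $\omega$-psh.
It satisfies $\psi\leq\chi(\log\varrho_A)\leq9\log\varrho_A$.
\end{proof}


\section{Orthogonal case}\label{sec:proof}

In this section we prove Theorem \ref{main} with $\delta=c_0/5$.

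\subsection{Reduction}\label{ssec:reduction}

A variety with a finite surjective morphism to a variety of general type is of general type.
Since an arithmetic group preserves some lattice, we may assume $\Gamma=\Or(L)$.
Let $Z\subset X$ have dimension $p\geq(1-\delta)n$.

We may also assume that $Z$ is full.
Indeed, let $\tilde Z$ be a component of the inverse image of $Z$, and let $L'$ be the smallest primitive sublattice with $\tilde Z\subset\PP(L'_{\C})$.
It has signature $(2,n')$ with $p\leq n'\leq n$.
Let $\D'$ be its domain and $\Gamma'$ its stabilizer in $\Gamma$.
The variety $\Gamma'\backslash\D'$ has finite morphisms to $X$ and to $\Or(L')\backslash\D'$.
The image $Z_1$ of $\tilde Z$ in $\Gamma'\backslash\D'$ is birational to $Z$, because an element of $\Gamma$ that sends a general point of $\tilde Z$ into $\tilde Z$ preserves $\tilde Z$, hence $L'$.
The image of $Z_1$ in $\Or(L')\backslash\D'$ is full, of dimension $p\geq(1-\delta)n'$, and it suffices to treat this variety.

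Let $u$ and $\psi$ be as in Propositions \ref{prop:cusp function} and \ref{prop:envelope}.
Let $\Theta$ be the density of $\omega^p$ in local coordinates on $\bar Z$.
The local weights
\begin{equation*}
\Phi=\log\Theta+\frac p3\,(u+\psi)
\end{equation*}
define a singular metric on the canonical bundle of $\Zo$.
By Lemma \ref{lem:standard} (2),
\begin{equation}\label{eqn:curvature}
dd^c\Phi\geq(p/3)\,\omega .
\end{equation}
Let $\Delta=\bar Z\setminus\Zo$.
From here on, constants implied by $O(\cdot)$ may depend on all the data.

\begin{proposition}\label{prop:boundary}
Every component of $\Delta$ has a point near which $\Delta=\{q=0\}$ for a coordinate $q$ and $\Phi\leq O(\log|\log|q||)$.
\end{proposition}

This implies Theorem \ref{main}.
Indeed, by Lemma \ref{lem:standard} (1) and $u,\psi\leq0$, the weights of our metric with respect to local frames of $K_{\bar Z}+\Delta$ are bounded above.
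So they extend to plurisubharmonic weights on $\bar Z$.
By Proposition \ref{prop:boundary}, the curvature current has generic Lelong number $\geq1$ along each component of $\Delta$.
By Siu's decomposition we may subtract $[\Delta]$ and still have a positive current.
Thus $c_1(K_{\bar Z})$ contains a closed positive current whose absolutely continuous part has positive top power, by \eqref{eqn:curvature}.
A line bundle with this property is big by \cite{Bo} Theorem 1.2.

\subsection{Local monodromy}\label{ssec:monodromy}

Take coordinates $(q,w)$ at a general point of a component $\{q=0\}$ of $\Delta$, and write $q=\exp(2\pi i\tau)$.
We shrink the neighborhood freely, and keep ${\rm Re}\,\tau$ bounded in all estimates.
The map to $X$ lifts to a map $[z(\tau,w)]$ to $\D$, with $[z(\tau+1,w)]=T[z(\tau,w)]$ for some $T\in\Gamma$.
We are free to replace $T$ by $-T$.

We use the monodromy theorem and the nilpotent orbit theorem \cite{Sc}.
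They say that $T=T_s\exp N$ with commuting rational $T_s$ and $N$, where $T_s$ has finite order $l$ and $N^3=0$, and that
\begin{equation*}
z(\tau,w)=\exp(\tau N)\,F(\tau,w),
\end{equation*}
where $F$ is a holomorphic function of $(q^{1/l},w)$ with values in $L_{\C}\setminus\{0\}$, also along $q=0$.
If $F_0(w)$ is its value at $q=0$, then $[\exp(\tau N)F_0(w)]\in\D$ for ${\rm Im}\,\tau\gg0$.

Up to an error exponentially small in ${\rm Im}\,\tau$, the function $(z,\bar z)$ equals the polynomial $(\exp(2i\,{\rm Im}\,\tau\,N)F_0,\bar F_0)$ in ${\rm Im}\,\tau$, which is eventually positive.
Moving to a point $w$ where its leading coefficient is nonzero, we may assume that
\begin{equation}\label{eqn:lower norm}
(z,\bar z)^{-1}=O(1).
\end{equation}

The vector $F_0(w)$ is an eigenvector of $T_s$.
Let $\zeta$ be its eigenvalue.
We write each eigenvalue of $T_s$ as $\zeta\exp(2\pi i\alpha)$ with $0\leq\alpha<1$, and call $\alpha$ its \textit{exponent}.
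We rescale $F$ so that one of its coordinates in the $\zeta$-eigenspace is $1$.
Then $F(\tau+1,w)=\zeta^{-1}T_sF(\tau,w)$.
So the component of $F$ in the eigenspace of exponent $\alpha$ is $q^{\alpha}$ times a holomorphic function of $(q,w)$.

Let $\sigma$ be the sum of the $p+1$ smallest exponents, counted with multiplicity.

\begin{lemma}\label{lem:density}
We have $\log\Theta\leq(\sigma-1)\log|q|^2+O(\log|\tau|)$.
\end{lemma}

\begin{proof}
Put $\Omega=z\wedge q\partial_qz\wedge\partial_{w_1}z\wedge\dots\wedge\partial_{w_{p-1}}z$.
By the definition of $\omega$, the function $|q|^2\Theta$ is a constant multiple of $|(\Omega,\bar\Omega)|/(z,\bar z)^{p+1}$.
For each of the $p+1$ factors of $\Omega$, the component of exponent $\alpha$ is $O(|\tau|^2|q|^{\alpha})$.
Hence $\Omega=O(|\tau|^{2p+2}|q|^{\sigma})$, and we conclude by \eqref{eqn:lower norm}.
\end{proof}

The next lemma is the place where we need the codimension to be small.

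\begin{lemma}\label{lem:Reid-Tai}
Suppose that $\sigma<1$.
After replacing $T$ by $-T$ if necessary, we have $\rk(T_s-1)\leq c$, and the exponent $\alpha_0$ of the eigenvalue $1$ satisfies $\alpha_0<4/n$.
\end{lemma}

\begin{proof}
Let $k=n-p$.
We choose the sign so that $\tr T_s\geq0$.
We use $\cos2\pi\alpha\geq1-2\pi\alpha$ for the $p+1$ smallest exponents and $\cos2\pi\alpha\geq-1$ for the other $k+1$.
This gives
\begin{equation*}
\tr T_s\geq{\rm Re}(\zeta^{-1}\tr T_s)\geq(n+2)-2k-9 .
\end{equation*}
On the other hand, the conjugates of a root of unity other than $1$ have average $\leq1/2$.
Since $T_s$ is rational, $\tr T_s\leq(n+2)-\rk(T_s-1)/2$.
Hence $\rk(T_s-1)\leq4k+18\leq c$.
At least $p+1-c$ of the $p+1$ smallest exponents are then equal to $\alpha_0$, and $p+1-c\geq n/4$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boundary}}\label{ssec:boundary}

If $\sigma\geq1$, the assertion follows from Lemma \ref{lem:density}.
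So we assume the conclusion of Lemma \ref{lem:Reid-Tai}.
If $T=1$, the map $[z]$ to $\D$ extends over $q=0$, and $\Theta$ is bounded.
In the remaining cases we use the bound $\log\Theta\leq-\log|q|^2+O(1)$ of Lemma \ref{lem:standard} (1).
It suffices to show that one of $(p/3)u$ and $(p/3)\psi$ is at most $\log|q|^2+O(1)$.

(1) Let $T_s=1$ and $N\ne0$.
The limit mixed Hodge structure has a one-dimensional top step in its Hodge filtration.
So the nontrivial Jordan blocks of $N$ are either one block of size $3$ or two blocks of size $2$.
Thus $N$ is skew and nilpotent of rank $2$, and $N=e\wedge v$ with $e$ rational isotropic and $v\in e^{\perp}$.

In the tube domain for $e$, the nilpotent orbit theorem gives $y=y_1+rv$.
Here $y_1$ stays in a compact subset of $\cC_e$ and $r={\rm Im}\,\tau-O(1)$.
Hence $v\in\overline{\cC}_e$.
Since $2N=T-T^{-1}$ is integral, $N\in\cN$.
We have $(y,y)=(y_1,y)+r(v,y)\geq r(v,y)$, that is, $1/\mu_N\geq r$.
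Proposition \ref{prop:cusp function} gives
\begin{equation*}
u\leq-\frac{{\rm Im}\,\tau}{20}+O(1)=\frac{1}{80\pi}\log|q|^2+O(1).
\end{equation*}
This is enough, since $p/3\geq80\pi$.

(2) Let $T_s\ne1$.
We put
\begin{equation*}
A=-(2-T-T^{-1})^9\in\End(L),
\end{equation*}
and first check that $A\in\cA$.
Let $U\subset L_{\R}$ be the subspace whose complexification is the sum of the eigenspaces of $T_s$ for $\zeta$ and $\bar\zeta$.
Since $\exp(\tau N)F_0\in U_{\C}$, the space $U$ contains a positive definite plane.
So $U^{\perp}$ is negative definite, and the skew nilpotent operator $N$ vanishes on it.
If $\zeta=1$, then $A=0$ on $U$ because $N^3=0$.
If $\zeta\ne1$, the order of $\zeta=\exp(-2\pi i\alpha_0)$ exceeds $n/4$, so $\zeta$ has at least six conjugates.
Then $N$ vanishes on the eigenspace of some conjugate of $\zeta$, and hence on $U$.
In both cases
\begin{equation*}
A=-(2-T_s-T_s^{-1})^9 .
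\end{equation*}
Thus $A$ is self-adjoint and diagonalizable, and $1\leq\rk A\leq c$.
The eigenvalues $\exp(\pm i\theta)$ of $T_s$ give the eigenvalue $-(2-2\cos\theta)^9\in[-R,0]$ of $A$, and this value determines $\cos\theta$.
So $U$ is an eigenspace of $A$.
Its eigenvalue $\gamma$ is $0$ if $\zeta=1$, and has at least three conjugates otherwise.
Hence $A\in\cA$.

Let $\lambda\ne\zeta,\bar\zeta$ be an eigenvalue of $T_s$.
Let $\alpha$ be its exponent and $\eta$ the corresponding eigenvalue of $A$.
By \eqref{eqn:lower norm} and the vanishing of $N$ on $U^{\perp}$, the $\lambda$-component of $z$ contributes $O(|q|^{2\alpha})$ to $\rho_{\eta}$.
The roots of unity $\lambda$ and $\zeta$ have degree $\leq n+2$, hence order $\leq n^{3/2}$.
Therefore $\alpha\geq n^{-3}$.
If $\alpha<1/n$, then $\lambda$ and $\zeta$ both have argument at most $8\pi/n$ in absolute value, and
\begin{equation*}
|\eta-\gamma|\leq(8\pi/n)^{18}\leq n^{-16}=1/b .
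\end{equation*}
In the notation of \S \ref{ssec:envelope}, this shows that
\begin{equation*}
h_A'=O(|q|^{2/n}), \qquad h_A''=O(|q|^{2/n^3}), \qquad g(h_A'')=O(|q|^2).
\end{equation*}
So $\varrho_A=O(|q|^{2/n})$, and Proposition \ref{prop:envelope} gives
\begin{equation*}
\frac p3\,\psi\leq\frac{3p}{n}\log|q|^2+O(1)\leq\log|q|^2+O(1).
\end{equation*}
This completes the proof of Proposition \ref{prop:boundary} and of Theorem \ref{main}.
\qed


\section{Unitary case}\label{sec:ball}

In this section we prove Theorem \ref{main ball}.
Let $K$ be the imaginary quadratic field, and let $L$ be the group $\Lambda$ with the trace form, scaled to be integral.
It has signature $(2,n)$ with $n=2m$.
We have $L_{\C}=W\oplus\bar W$ with $W=\Lambda\otimes_{\mathcal{O}_K}\C$, and $\mathbb{B}=\D\cap\PP(W)$ for a suitable choice of $\D$.
The morphism ${\rm U}(\Lambda)\backslash\mathbb{B}\to X$ is finite.

Let $Z$ be a subvariety of the ball quotient of dimension $p\geq(1-\delta)m\geq n/3$.
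As in \S \ref{ssec:reduction}, we may assume that no component of its inverse image lies in a $K$-rational hyperplane.
A vector of $W$ orthogonal to $v\in L_{\Q}$ is orthogonal to $Kv$, so the image of $Z$ in $X$ is full.
We pull back $u$ and $\psi$ to a small Zariski open set of $Z$ and define $\Phi$ as before.

The local monodromy $T$ now lies in ${\rm U}(\Lambda)$, and we are free to multiply it by a unit of $\mathcal{O}_K$.
The function $F$ takes values in $W$.
So Lemma \ref{lem:density} holds with $\sigma$ the sum of the $p+1$ smallest among the $m+1$ exponents of $T_s|_W$.
The argument of \S \ref{ssec:boundary} applies without change once we have the following.

\begin{lemma}
Suppose that $\sigma<1$ and that $\delta$ is sufficiently small.
After multiplying $T$ by a unit, we have $\rk(T_s-1)\leq c$ and $\alpha_0<4/n$.
\end{lemma}

\begin{proof}
Let $\lambda\notin K$ be a root of unity of order $r$.
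Its conjugates over $K$ form an orbit of a subgroup of index $\leq2$ in $(\Z/r)^{\times}$.
By the classical bound for quadratic Gauss sums, their average has absolute value at most $(1+\sqrt r)/\varphi(r)$, which tends to $0$ as $r\to\infty$.
For each $r$ there are only finitely many such averages, and all have absolute value $<1$.
So they are bounded by an absolute constant $\theta<1$.
We take $\theta\geq\cos(\pi/6)$.

As in Lemma \ref{lem:Reid-Tai}, we have
\begin{equation*}
|\tr(T_s|_W)|\geq(m+1)-2(m-p)-7 .
\end{equation*}
After multiplying by a unit, we may assume that $1$ is a unit closest in argument to this trace.
Every other unit then makes an angle $\geq\pi/6$ with it.
The characteristic polynomial of $T_s|_W$ has coefficients in $K$.
Projecting the eigenvalues to the direction of the trace, we obtain
\begin{equation*}
|\tr(T_s|_W)|\leq(m+1)-(1-\theta)\rk(T_s|_W-1).
\end{equation*}
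Hence $\rk(T_s-1)=2\rk(T_s|_W-1)\leq C(m-p+1)\leq c$.
The bound for $\alpha_0$ follows as before.
\end{proof}


\section{Pluricanonical maps}\label{sec:canonical}

In this section we apply Theorem \ref{main} to the variety $X=\Or(L)\backslash\D$ itself.
By \cite{G-H-S} and the appendix of \cite{Ma1}, for $n\geq9$ it has a projective toroidal compactification $\bar X$ with canonical singularities.
Ma's theorem says that the pluricanonical maps of $\bar X$ are eventually birational.
We can now bound the locus where they fail to be an embedding.

\begin{corollary}
Let $\delta$ and $n\geq n_0$ be as in Theorem \ref{main}.
There is a closed subset $Y\subset X$ of codimension greater than $\delta n$ such that $|kK_{\bar X}|$ defines an embedding of $X\setminus Y$ for all sufficiently large and divisible $k$.
In particular, every subvariety of $X$ of codimension at most $\delta n$ is mapped birationally onto its image in the canonical model.
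\end{corollary}

\begin{proof}
The divisor $K_{\bar X}$ is big.
Its large and divisible multiples define an embedding outside the augmented base locus $\mathbf{B}_+(K_{\bar X})$.
On a projective klt variety with big canonical divisor, every component of this locus is uniruled (\cite{B-B-P} Theorem A).
A uniruled variety is not of general type.
By Theorem \ref{main}, every component of $Y=X\cap\mathbf{B}_+(K_{\bar X})$ therefore has codimension greater than $\delta n$.
\end{proof}


\end{document}
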